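\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\A{\mathbb A}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\P{\mathbb P}\def\L{\mathbb L}\def\V{\mathbb V}\def\Gm{\mathbb G_m}
\def\cH{\mathscr H}\def\cA{\mathscr A}\def\cK{\mathscr K}\def\cN{\mathscr N}\def\cL{\mathscr L}
\def\fg{\mathfrak g}\def\ot{\otimes}\def\ol{\overline}
\def\DM{\mathrm{DM}}\def\Mot{\mathrm{Mot}}\def\Sym{\mathrm{Sym}}
\def\Pic{\mathrm{Pic}}\def\Nm{\mathrm{Nm}}\def\fin{\mathrm{fin}}
\def\SL{\mathrm{SL}}\def\SO{\mathrm{SO}}\def\Sp{\mathrm{Sp}}

\begin{document}
\title{The Hodge conjecture for hypergeometric families}
\author{Claude}
\date{Autonomous unpublished manuscript}
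\maketitle

\section{Introduction}

The generalized hypergeometric series
\[
{}_nF_{n-1}\left({\alpha_1,\dots,\alpha_n\atop\beta_1,\dots,\beta_{n-1}};x\right)
=\sum_{m\ge0}\frac{(\alpha_1)_m\cdots(\alpha_n)_m}{(\beta_1)_m\cdots(\beta_{n-1})_m}\frac{x^m}{m!}
\]
with rational parameters is a period function. Its differential equation is solved by Euler integrals
\[
\int_{t_1\cdots t_n=x}\ \prod_{i=1}^n t_i^{a_i}(1-t_i)^{b_i-a_i}\,\frac{dt_2}{t_2}\cdots\frac{dt_n}{t_n},
\]
and these define a motive $H(a,b)$ over $\ol\Q(x)$. A closed formula for the series ought to be explained by algebraic cycles on such motives.

Asakura and Otsubo \cite{AO}, following their work with Terasoma \cite{AOT}, obtained a logarithmic formula for ${}_3F_2$ in this way. An interlacing condition forces a hypergeometric variation of Hodge structure to have type $(1,1)$. The Lefschetz theorem then shows that it is spanned by divisors, and the regulator against a divisor is a logarithm. The middle step is special to divisors. In higher codimension it is a case of the Hodge conjecture.

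This paper constructs the required cycles in every dimension. We show that in a one-parameter hypergeometric family, and in any product of such families, \emph{every cohomology class with finite monodromy orbit comes from products of Fermat curves by algebraic correspondences}. The Hodge conjecture for CM abelian varieties was recently proved \cite{OAI}, \cite{Milne}. Combining the two results gives the Hodge and Tate conjectures for almost all members of these families. For example, let
\begin{equation}\label{dwork}
X_y:\quad z_1^n+\cdots+z_n^n=ny\,z_1\cdots z_n\qquad(n\ge3)
\end{equation}
be the Dwork hypersurface. Then:
\begin{itemize}
\item for all but countably many $y\in\C$, the Hodge conjecture holds for every power of $X_y$;
\item for each prime $\ell$ and all but finitely many $y\in\Q$, the $\ell$-adic Tate conjecture holds for every power of $X_y$.
\end{itemize}
The fibre $y=0$ is the Fermat variety, studied by Shioda \cite{Shioda} and now covered by \cite{OAI}. To our knowledge neither statement above was known for general $n$.

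\medskip

The proof is a computation of exponential sums in a Grothendieck ring of motives, in the style of \cite{CL}. Homological motives satisfy the Krull--Schmidt theorem, so an identity in this ring produces algebraic cycles (compare \cite{AK}). The main case is that of finite monodromy. We treat it uniformly, without the list of Beukers and Heckman \cite{BH}. The associated Artin motive has Euler characteristic $-1$ on $\Gm$, so it is its own determinant for multiplicative convolution. We compute that determinant by Brauer induction and geometric class field theory.

Several ideas are borrowed. The use of Brauer induction and of symmetric powers of curves is Deligne's method for $\varepsilon$-factors \cite{DeligneEps}, and Schoen \cite{Schoen} constructed cycles from the same geometry. That determinants of Mellin transforms are hypergeometric was shown for $D$-modules by Loeser and Sabbah \cite{LS}. Our proof of the multiplication formula is in the spirit of Terasoma \cite{Terasoma} and Otsubo--Yamazaki \cite{OY}. The cycle in \S\ref{det-sect} comes from the Hecke eigensheaves of Heinloth--Ng\^o--Yun \cite{HNY} and Kamgarpour--Yi \cite{KY}, although our account of it is self-contained.

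\section{Main Theorem}

Put $k=\ol\Q\subset\C$. Let $\Omega$ be an algebraic closure of the rational function field $k(y)$.

\begin{defn}\label{type}
Let $f_1,\dots,f_r$ $(r\ge0)$ be Laurent polynomials on a split torus $T$, with nonzero coefficients in $k^\times y^{\Z}$. Write
\[
u_1f_1+\cdots+u_rf_r=\sum_{i=1}^m c_i\chi_i
\]
with distinct characters $\chi_i$ of $T\times\Gm^r$. We call $\{f_1=\cdots=f_r=0\}\subset T$ a \emph{circuit variety} if the lattice $\{\gamma\in\Z^m\mid\prod\chi_i^{\gamma_i}=1\}$ is zero, or is generated by one $\gamma$ with $\prod c_i^{\gamma_i}\notin k$.

A smooth projective variety $X$ over $k(y)$ is of \emph{hypergeometric type} if $X_\Omega$ is a finite disjoint union of locally closed subvarieties, each isomorphic to a product of circuit varieties.
\end{defn}

This class is closed under products. Stratifying by torus orbits shows that it contains \eqref{dwork}. For the same reason it contains every smooth hypersurface $m_1+\cdots+m_n+ym_0=0$ in $\P^{n-1}$, where the $m_i$ are distinct monomials and the exponent vectors of $m_1,\dots,m_n$ are independent. It also contains the smooth complete intersections in projective toric varieties whose equations satisfy the condition of Definition \ref{type}, such as the mirror quintic.

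Extend $X$ to a smooth projective family over a dense open set $U\subset\A^1_k$. For $y\in U(\C)$, let $H^*(X_y,\Q)^\fin$ be the space of classes with finite orbit under $\pi_1(U(\C),y)$.

\begin{thm}[Fixed Part]\label{main}
Let $X$ be of hypergeometric type and let $y\in U(\C)$. There are finitely many algebraic correspondences from products of Fermat curves to $X_y$ whose images span $H^*(X_y,\Q)^\fin$.
\end{thm}

The key case is the following. A \emph{datum} of rank $n$ is a pair $a,b\in(\Q/\Z)^n$ with $a_i\ne b_j$ for all $i,j$. By \cite[Theorem 4.8]{BH}, the monodromy of $H(a,b)$ is finite if and only if the fractional parts $(\{sa_i\})_i$ and $(\{sb_i\})_i$ interlace for every $s\in\hat\Z^\times$. Jacobi motives are recalled in \S\ref{def-sect}.

\begin{thm}\label{finite}
Suppose that $H(a,b)$ has finite monodromy, and let $V$ be the Artin motive over $k(x)$ with the same monodromy. Then $H(a,b)\cong V\ot J$ as homological motives over $k(x)$, for some Jacobi motive $J$.
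\end{thm}

Theorems \ref{main} and \ref{finite} do not use \cite{OAI}. The three corollaries below use its main result (see also \cite[Theorem 2.1]{Milne}): \emph{every rational Hodge class on a complex abelian variety of CM type is algebraic}. In all three, $X$ is of hypergeometric type.

\begin{cor}[Hodge Conjecture]\label{hodge}
For all but countably many $y\in U(\C)$, the Hodge conjecture holds for $X_y^r\times A$, for every $r\ge1$ and every CM abelian variety $A$.
\end{cor}

\begin{cor}[Tate Conjecture]\label{tate}
Fix a prime $\ell$ and an integer $d$. For all but finitely many $y\in U(\ol\Q)$ of degree at most $d$, the following holds for all $r$ and $p$. Every class in $H^{2p}(X^r_y,\Q_\ell(p))$ fixed by an open subgroup of the Galois group is a $\Q_\ell$-linear combination of algebraic classes.
\end{cor}

The third corollary is the geometric step of \cite[\S4]{AO} in arbitrary dimension.

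\begin{cor}[Logarithmic Formula]\label{log}
Let $y$ be transcendental and outside the exceptional set of Corollary \ref{hodge}. Let $\eta\in\mathrm{CH}^{p+1}(X_\Omega,1)$, and let $h$ be a Hodge class on $X_y$ of codimension $\dim X-p$. Then $\langle\mathrm{reg}\,\eta,h\rangle\in\C/2\pi i\Q$ belongs to $\Q\log\ol{\Q(y)}^\times$.
\end{cor}

We prove nothing about the extra Hodge classes on special fibres, or about equations whose monomials satisfy two or more independent relations.

\section{Hypergeometric Motives}

\subsection{Definition}\label{def-sect}
All motives have coefficients in $\ol\Q$, and all base fields contain $k$. We embed $k(x)$ and $\Omega$ in $\C$ by choosing transcendental numbers.

Let $\DM(S)$ be the category of constructible motives over $S$, with its six operations \cite{CD} and its Betti realization \cite{Ayoub}. Let $K_0(S)$ be its Grothendieck ring. Over a field $F$, the Chow motives are the objects of weight zero, and their Grothendieck ring is $K_0(F)$ \cite{Bondarko}. Hence there is a ring homomorphism $K_0(F)\to K_0(\Mot(F))$, where $\Mot(F)$ is the pseudo-abelian category of motives modulo homological equivalence. We write $\L$ for the Lefschetz motive.

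For a unit $f$ and $a\in\Q/\Z$, let $f^a$ be the rank one Kummer motive. It is multiplicative in $f$ and in $a$, and it is trivial when $f$ lies in an algebraically closed field of constants. If $a\ne0$ and $f$ has zeros, we extend $f^a$ by zero.

For $a,b,a+b\neq0$ put $J(a,b)=R\Gamma_c(\A^1,t^a(1-t)^b)$. This is a rank one summand of $h^1$ of a Fermat curve, and $J(a,b)\ot J(-a,-b)\cong\L$. A \emph{Jacobi motive} is a tensor product of such motives and an integral power of $\L$. The letter $J$ denotes a Jacobi motive which may change from line to line.

Let $*$ denote convolution with compact supports on $\Gm$. For a datum $(a,b)$ put
\[
B(a_i,b_i)=x^{a_i}(1-x)^{b_i-a_i},\qquad \cH(a,b)=B(a_1,b_1)*\cdots*B(a_n,b_n).
\]
In rank $0$ this is the unit for convolution. For $n\ge1$ the generic fibre is
\[
H(a,b)=R\Gamma_c(E,\cK_{a,b}),\qquad \cK_{a,b}=\prod t_i^{a_i}(1-t_i)^{b_i-a_i},
\]
where $E=\{t\in(\A^1\setminus\{0,1\})^n\mid t_1\cdots t_n=x\}$. We write $H(a,b;\xi)$ for its base change along $x\mapsto\xi\in\Omega\setminus k$. Directly from the definition,
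\begin{equation}\label{elem}
H(a+e,b+e)\cong x^e\ot H(a,b),\qquad H(a,b;1/\xi)\cong H(-b,-a;\xi).
\end{equation}

\begin{lem}\label{pure}
$H(a,b)$ is a Chow motive, and its dual is $H(-a,-b)\ot\L^{1-n}$.
\end{lem}
\begin{proof}
The variety $t_1\cdots t_n=x$ is a translate of the torus with cocharacter lattice $\{v\in\Z^n\mid\sum v_i=0\}$. The hyperplanes $v_i=0$ cut out a complete fan with rays $e_i-e_j$. Subdivide it into simplicial cones without adding rays. Linearly independent vectors $e_i-e_j$ span a primitive sublattice, so we get a smooth toric compactification. Each $t_i$ extends to a map to $\P^1$.

On a boundary orbit, the $t_i$ which remain units are independent characters. On the open orbit any $n-1$ of them are independent, and they are not all $1$ since $x\ne1$. So the complement of $E$ is a normal crossing divisor. The exponent of $\cK_{a,b}$ is $a_i-b_j$ along the divisor of $e_i-e_j$, and $b_i-a_i$ along $t_i=1$. All these are nonzero, so the two extensions $j_!\cK_{a,b}$ and $j_*\cK_{a,b}$ agree. Thus $R\Gamma_c=R\Gamma$ has weights both $\le0$ and $\ge0$. Verdier duality gives the second assertion.
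\end{proof}

The realization of $H(a,b)$ lies in degree $n-1$ and is a local system $\V(a,b)$ on $\P^1\setminus\{0,1,\infty\}$. Let $G$ be the identity component of its algebraic monodromy group. It is semisimple \cite[4.2.9]{HodgeII}. We use the following known facts; see \cite[Theorems 5.3, 5.8, 6.5]{BH} and \cite[Theorem 3.5.8 and Chapters 5, 8]{Katz}.

\begin{thm}[Beukers--Heckman, Katz]\label{BH}
$\V(a,b)$ is irreducible of rank $n$. The eigenvalues of the local monodromy are $e^{2\pi ia_j}$ at $0$ and $e^{-2\pi ib_j}$ at $\infty$. At $1$ it is a nontrivial pseudo-reflection of determinant $e^{2\pi i\sum(b_j-a_j)}$. At least one of the following holds:
\begin{enumerate}
\item[(a)] $G=1$;
\item[(b)] for some $m>1$, both multisets $a$ and $b$ are stable under adding $1/m$;
\item[(c)] $G$ is $\SL_n$, $\Sp_n$ or $\SO_n$ in its standard representation.
\end{enumerate}
For $G=\Sp_n$ with $n\ge4$ the pseudo-reflection is a symplectic transvection. For $G=\SO_n$ with $n\ge3$ it is an orthogonal reflection.
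\end{thm}

For a set $\Sigma$ of objects of $\Mot(\Omega)$, let $\langle\Sigma\rangle$ consist of the direct summands of finite sums of tensor products of Jacobi motives and members of $\Sigma$.

\begin{lem}\label{KS}
\begin{enumerate}
\item If the class of $M\in\Mot(\Omega)$ is an integral combination of classes of objects of $\langle\Sigma\rangle$, then $M\in\langle\Sigma\rangle$.
\item Let $M,M'\in\Mot(k(x))$. Suppose that the monodromy of $M$ is irreducible and ramified at $x=1$, and that $M'$ is zero or has irreducible monodromy. If $[M]=\pm[M']+\sum_e x^eC_e$ with $C_e\in K_0(k)$, then $M\cong M'$.
\end{enumerate}
\end{lem}
\begin{proof}
$\Mot(F)$ is pseudo-abelian with finite-dimensional Hom spaces. It is therefore a Krull--Schmidt category, and $K_0(\Mot(F))$ is free on the indecomposable objects. This gives (1).

For (2), the realization is faithful and morphisms commute with monodromy. So $M$ is indecomposable, and so is $M'$ unless it is zero. A motive $x^e\ot C$ with $C\in\Mot(k)$ is unramified at $1$, so $M$ is not a summand of it. Compare the coefficients of $M$ on the two sides.
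\end{proof}

\subsection{Motivic exponential sums}
Put $K_0^{\exp}(S)=K_0(S\times\A^1)/\mathrm{pr}^*K_0(S)$, with the product given by additive convolution in $\A^1$. The zero section gives a ring homomorphism $K_0(S)\to K_0^{\exp}(S)$. It has the retraction
\[
\rho=i_0^*-i_1^*:K_0^{\exp}(S)\longrightarrow K_0(S),
\]
which is $K_0(S)$-linear and commutes with $f^*$ and $f_!$.

We regard classes as functions on $S$ and write $f_!$ as a sum over the fibres. Let $\psi(f)$ be the class of the graph of a function $f$. Then $\psi(f+f')=\psi(f)\psi(f')$, and
\begin{equation}\label{orth}
\sum_{u\in\A^1}\psi(uf)=\L\cdot1_{f=0},\qquad \sum_{t\in\Gm}t^a=0\quad(a\ne0).
\end{equation}
Put $g(a)=\sum_{t\in\Gm}t^a\psi(t)$. The substitutions used over finite fields give
\[
g(0)=-1,\qquad g(a)g(-a)=\L,\qquad g(a)g(b)=[J(a,b)]\,g(a+b),
\]
where $a\ne0$ in the second formula and $a,b,a+b\ne0$ in the third. Hence the \emph{Gauss monomials} $\mu=\pm\L^r\prod g(a_i)$ form a group, and each of them equals $\pm[J]g(e)$ for some $e$. Since $\rho(g(e))=-1$, we get
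\begin{equation}\label{rho}
\rho(\mu)=\pm[J].
\end{equation}

Let $R$ be $K_0^{\exp}(\Gm)$ with the product $*$. Let $\delta_c$ be the class of the point $c\in k^\times$, so that $(\delta_c*\phi)(x)=\phi(x/c)$. The power maps $[m]$ induce ring endomorphisms $[m]_!$ of $R$. Put
\[
\Gamma_a=x^a\psi(x),\qquad \check\Gamma_b=x^b\psi(-1/x)=\delta_{-1}*[-1]_!\Gamma_{-b}.
\]
Since $(\Gamma_a*\check\Gamma_b)(x)=x^b\sum_{t\ne0}t^{a-b}\psi(t(1-1/x))$, we have
\begin{equation}\label{refl}
\Gamma_a*\check\Gamma_b=g(a-b)B(a,b)\quad(a\ne b),\qquad \Gamma_a*\check\Gamma_a=\L\delta_1-x^a .
\end{equation}

We shall use symmetric powers for convolution on a commutative algebraic group. Let $f$ be a map from a smooth curve $C$ to the group, and let $L$ be a rank one local system of finite order on $C$. Then
\begin{equation}\label{sym}
\Sym^e(f_!L)=f^{(e)}_!L^{(e)} .
\end{equation}
Here $f^{(e)}$ is the induced map on the symmetric power $C^{(e)}$, and $L^{(e)}$ is the rank one local system to which $L^{\boxtimes e}$ descends.

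\begin{lem}[Multiplication formula]\label{mult}
For $m\ge1$, $[m]_!\Gamma_a$ is a Gauss monomial times the convolution of $\delta_{m^m}$ and the $m$ classes $\Gamma_b$ with $mb=a$.
\end{lem}
\begin{proof}
Twisting by a Kummer motive, we may assume $a=0$. Regard $\Gamma_b$ as an object on the group $\Gm\times\mathbb G_a$. Then $M=\bigoplus_{mb=0}\Gamma_b$ is the direct image of the unit object under $t\mapsto(t^m,t^m)$.

The elementary symmetric functions $e_1,\dots,e_j$ are coordinates on $\Gm^{(j)}$. For $j\ge2$ the class of $\Sym^j\Gamma_b$ in $R$ is zero, by \eqref{sym} and summation of $\psi(e_1)$ over $e_1$. Hence $[\Sym^mM]$ is the convolution of the $\Gamma_b$.

On the other hand, \eqref{sym} gives $[\Sym^mM](x)=\sum_{e_m^m=x}\psi(p_m)$, where
\[
p_m=(-1)^{m-1}me_m+q(e_1,\dots,e_{m-1})
\]
is the $m$-th power sum. The polynomial $q$ is affine-linear in the variables $e_j$ with $j>m/2$. The coefficient of such an $e_j$ is $\pm me_{m-j}$ plus a polynomial without constant term in the $e_i$, $i<m-j$. Summing over these $e_j$ therefore forces $e_i=0$ for all $i<m/2$. If $m$ is even, there remains $\sum\psi(\pm\frac m2e_{m/2}^2)=g(1/2)$. So $\sum\psi(q)$ is a Gauss monomial. The remaining sum over $e_m$ is $\delta_{m^{-m}}*[m]_!\Gamma_0$.
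\end{proof}

Let $\cN\subset R$ be the $K_0^{\exp}(k)$-span of the classes $x^a$. It is an ideal, because $x^a*\phi=x^a\sum_tt^{-a}\phi(t)$. Let $R_0$ be the subring generated by the Gauss monomials and the classes $\delta_c$, $x^a$, $[m]_!\Gamma_a$. The same formula shows that the $\Z$-span $\cN_0$ of the classes $\mu x^a$ is an ideal of $R_0$. It is stable under $[m]_!$ for $m\ne0$.

For $\phi,\phi'\in R_0$ we write
\[
\phi\sim\phi'\quad\text{if}\quad \phi\equiv\mu\,\delta_c*\phi'\pmod{\cN_0}\ \text{ for some }\mu\text{ and }c .
\]
By \eqref{refl}, the convolutions of some $\Gamma_a$ and equally many $\check\Gamma_b$ form a group modulo $\sim$. Each element of this group is represented by $\cH(a,b)$ for a datum of rank $\ge0$.

For $0\ne\gamma\in\Z^m$ with $\sum\gamma_i=0$ and $\alpha\in(\Q/\Z)^m$, put
\[
\Psi_{\gamma,\alpha}(x)=\sum_{u\in\Gm^m,\ u^\gamma=x}u^\alpha\,\psi(u_1+\cdots+u_m)
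\]
(compare \cite{BCM}). This is the convolution of the $[\gamma_i]_!\Gamma_{\alpha_i}$, where $[0]_!\Gamma_a=g(a)\delta_1$. So Lemma \ref{mult} gives
\begin{equation}\label{circuit}
\Psi_{\gamma,\alpha}\sim\cH(a,b)\quad\text{for some datum }(a,b).
\end{equation}
If $\sum\alpha_i=0$, summation over the diagonal $\Gm$ gives
\begin{equation}\label{proj}
\Psi_{\gamma,\alpha}(x)=\sum_{u\in\Gm^m/\Gm,\ u^\gamma=x}\bigl(\L\cdot1_{\sum u_i=0}-1\bigr)u^\alpha .
\end{equation}

\begin{lem}\label{twist}
\begin{enumerate}
\item Reordering $a$ and $b$ changes $H(a,b)\in\Mot(k(x))$ only by a Jacobi motive.
\item Let $n\ge2$ and $\V(a',b')\cong\V(a,b)\ot L$ with $L$ of rank one. Then, up to order, $(a',b')=(\epsilon a+e,\epsilon b+e)$ for some $e\in\Q/\Z$ and $\epsilon=\pm1$. If $n\ge3$ one can take $\epsilon=1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{refl}, $\prod g(a_i-b_i)\cdot\cH(a,b)$ does not depend on the ordering. Apply \eqref{rho} and Lemma \ref{KS}(2).

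(2) At $x=1$, the eigenvalue $1$ has multiplicity at least $n-1$ on both hypergeometric systems. If $n\ge3$, this forces $L$ to be unramified at $1$. If $n=2$, either $L$ or $L'=L\ot\det\V(a,b)$ is unramified at $1$, and $\V(a,b)\ot L\cong\V(-a,-b)\ot L'$. A rank one system unramified at $1$ is a power of $x$. Now compare the eigenvalues at $0$ and $\infty$.
\end{proof}

\subsection{Finite monodromy}
Call an object of $\DM(\Gm)$ \emph{negligible} if it is a direct summand of a finite sum $\bigoplus x^e\ot C_e$ with $C_e\in\DM(k)$. This property is preserved by convolution with any object.

A negligible object is itself of the form $\bigoplus x^e\ot C'_e$, so its class lies in $\cN$. Indeed, there are no nonzero morphisms between terms with different $e$. Moreover
\[
\mathrm{End}(x^e\ot C)=\mathrm{End}(C)\oplus\mathrm{Hom}(C,C(-1)[-1]),
\]
and the second summand is an ideal of square zero. So every idempotent is conjugate to a constant one.

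Let $\pi:\widetilde C\to\Gm$ be a finite, possibly ramified, Galois cover by a smooth connected curve, with group $\Pi$. For a representation $W$ of $\Pi$ put
\[
V_W=(\pi_*\mathbf 1\ot W)^\Pi\in\DM(\Gm),\qquad d_W=-\chi_c(\Gm,V_W).
\]
Both are additive in $W$.

\begin{prop}\label{convdet}
There are a datum $(a,b)$, a Gauss monomial $\mu$ and $c\in k^\times$ such that
\[
[\Sym^{d_W}V_W]\equiv\mu\,\delta_c*\cH(a,b)\pmod\cN .
\]
Moreover, the object $\Sym^eV_W$ is negligible for all large $e$.
\end{prop}
\begin{proof}
\emph{Monomial representations.} Let $W$ be induced from a character $\chi$ of a subgroup $\Pi'$. Then $V_W=f_!L$. Here $C\subset\widetilde C/\Pi'$ is the open set where $\chi$ is unramified, $f:C\to\Gm$ is the projection, and $L$ is the rank one system given by $\chi$. Write $C=\ol C\setminus D$ with $\ol C$ projective of genus $\mathsf g$. Then $d=d_W=2\mathsf g-2+|D|\ge0$.

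Let $\Pic^e$ classify the pairs $(\cL,\iota)$ of a line bundle of degree $e$ on $\ol C$ and a trivialization of $\cL|_D$. The group $\Pic^0$ is an extension of the Jacobian by the torus $T=\Gm^D/\Gm$. The fibre of the Abel--Jacobi map $j:C^{(e)}\to\Pic^e$ over $(\cL,\iota)$ is the affine space
\[
\{s\in H^0(\cL)\mid s|_D=\iota\}.
\]
By geometric class field theory \cite[Chapters V, VI]{Serre}, we have $f^{(e)}=\Nm\circ j$ and $L^{(e)}=j^*L_{\Pic}$. Here $\Nm$ is a homomorphism from $\coprod\Pic^e$ to $\Gm$, and $L_\Pic$ is a multiplicative rank one local system.

Since $f$ is not constant, $\Nm$ is nontrivial on $\Pic^0$, and hence on $T$. Choose a cocharacter of $T$ whose composite with $\Nm$ is $[m]$, $m>0$. The action map $\Gm\times\Nm^{-1}(1)\to\Pic^e$ is finite \'etale, and $L_\Pic$ pulls back to an exterior product. It follows that $\Nm_!L_\Pic$ is negligible.

For $e>d$ we have $H^1(\cL(-D))=0$, so $j$ is a bundle of affine spaces. By \eqref{sym}, $\Sym^eV_W$ is then negligible.

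Now let $e=d$. Where $\cL\not\cong\omega(D)$, the map $j$ is a bundle of affine spaces of dimension $\mathsf g-1$. Residues $(u_p)_{p\in D}$ identify the locus $\cL\cong\omega(D)$ with $T$. There the fibre is $\A^{\mathsf g}$ if $\sum u_p=0$, and it is empty otherwise. Therefore
\[
[j_!\mathbf 1]=\L^{\mathsf g-1}\Bigl(1+1_T\cdot\bigl(\L\cdot1_{\sum u_p=0}-1\bigr)\Bigr).
\]
On this locus $L_\Pic=u^\alpha$ and $\Nm=cu^\gamma$, with $\sum\alpha_p=0$, $\sum\gamma_p=0$ and $\gamma\ne0$. By \eqref{sym} and \eqref{proj},
\[
[\Sym^dV_W]\equiv\L^{\mathsf g-1}\delta_c*\Psi_{\gamma,\alpha}\pmod\cN .
\]
By \eqref{circuit}, this has the required form.

\emph{General representations.} The series
\[
\sigma(W)=\sum_e[\Sym^eV_W]\,t^e\in(R/\cN)[[t]]
\]
takes direct sums to products. By Brauer's theorem, $W\oplus W'\cong W''$ where $W'$ and $W''$ are sums of monomial representations. By the first part, $\sigma(W')$ and $\sigma(W'')$ are polynomials of degrees $d_{W'}$ and $d_{W''}$. Their leading coefficients lie in the group of units of the form $\mu\,\delta_c*\cH(a,b)$.

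For $e>d_{W''}$ the object $\Sym^eV_{W''}$ is negligible, and hence so is its summand $\Sym^eV_W$. Thus $\sigma(W)$ is a polynomial. The equation $\sigma(W)\sigma(W')=\sigma(W'')$ shows that it has degree $d_W$, and that its leading coefficient lies in the same group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $W$ be the monodromy representation of $\V(a,b)$. The object $V_W$ has rank $n$ away from $1$ and a stalk of dimension $n-1$ at $1$. So $d_W=1$, and Proposition \ref{convdet} computes $[V_W]$ itself. Apply $\rho$ and pass to the generic point. This gives
\[
[V]=\pm[J\ot H(a',b')(x/c)]+\sum_ex^eC_e,\qquad C_e\in K_0(k),
\]
where the first term is zero if $(a',b')$ has rank $0$. By Lemma \ref{KS}(2), $V\cong J\ot H(a',b')(x/c)$. Comparing local monodromies, we find that $c=1$ and that $(a',b')$ is a reordering of $(a,b)$. Lemma \ref{twist}(1) finishes the proof.
\end{proof}

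\subsection{Clausen's formula}
The next proposition is a motivic form of Clausen's identity. For the finite field version see \cite{EG}.

\begin{prop}\label{clausen}
Suppose $G=\SO_3$, and let $\xi\in\Omega\setminus k$. Then $H(a,b;\xi)\in\langle\Sigma\rangle$, where $\Sigma$ consists of the motives $H(a',b';c\xi)$ of rank $2$ with $c\in k^\times$.
\end{prop}
\begin{proof}
$\V(a,b)$ is a rank one twist of its dual. By Lemma \ref{twist} and \eqref{elem}, we may assume that the multisets $a$ and $b$ are stable under negation. They are disjoint and have three elements each. After a further shift by $1/2$ if necessary,
\[
a=(0,\alpha,-\alpha),\qquad b=(\tfrac12,\beta,-\beta),\qquad \alpha\ne\tfrac12 .
\]
Put $\phi(r)=(1-r)^2/r$ for $r\ne0,1$, and $\Phi_\beta=\phi_!(r^\beta)$. Apply \eqref{proj} with $\gamma=(-1,2,-1)$, exponents $(\beta,0,-\beta)$ and $u=(r,1-r,-1)$. Together with Lemma \ref{mult}, this gives $\Phi_\beta\sim\Gamma_0*\Gamma_{1/2}*\check\Gamma_\beta*\check\Gamma_{-\beta}$. Hence, by \eqref{refl},
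\[
\cH(a,b)\sim\Phi_\beta*[-1]_!\Phi_\alpha*B(0,\tfrac12).
\]
Put $\nu=\beta+\frac12$ and $\lambda=\alpha+\frac12\ne0$. Since $\phi(r)^{1/2}=r^{1/2}$, the value of the right side at $x$ is
\[
I=\sum_{r,w\ne0,1}r^\nu w^\lambda\Delta^{1/2},\qquad \Delta=w\bigl(\phi(r)-x\phi(w)\bigr).
\]
By \eqref{rho} and Lemma \ref{KS}(1), it suffices to show, for $x\in k^\times\xi$, that $I$ is a combination of classes of objects of $\langle\Sigma\rangle$.

Choose $z\in\Omega$ with $z^2=1-x$. Put $q(s)=s+s^{-1}-2z$, with roots $\theta^{\pm1}$, and $Q(\nu,\lambda)=\sum_{s\ne0}s^\nu q(s)^\lambda$. In the product $Q(\nu,\lambda)Q(-\nu,-\lambda)$, with variables $s$ and $t$, substitute $r=s/t$ and $w=q(s)/q(t)$. The summand becomes $r^\nu w^\lambda$. The variable $t$ is determined by
\[
(r-w)t^2-2z(1-w)t+(r^{-1}-w)=0,
\]
whose discriminant is $4\Delta$. So the fibre over $(r,w)$ has class $1+\Delta^{1/2}$, away from the curves $r=1$, $r=\theta^{\pm2}$, $w=1$ and $w=r^{\pm1}$.

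These curves are translates of subtori. On $w=1$ we have $\Delta=\phi(r)$, and on the others $\Delta$ is a square. Thus on each of them, off a finite set, both the fibre class and $\Delta^{1/2}$ are sums of Kummer classes. The only infinite fibre is the rational curve $s=t$ over $(1,1)$. It follows that
\[
I-Q(\nu,\lambda)Q(-\nu,-\lambda)\in\Z[\L].
\]

Finally, substituting $(u_1,u_2,u_3)=(us,u/s,-2zu)$ gives
\[
g(-\lambda)Q(\nu,\lambda)=\sum_{s,u\ne0}s^\nu u^{-\lambda}\psi(uq(s))=\Psi_{(1,1,-2),(\nu,0,-\nu-\lambda)}\Bigl(\frac1{4z^2}\Bigr).
\]
By Lemma \ref{mult} with $m=2$ and \eqref{refl}, this is a combination, with Gauss monomials as coefficients, of $1$ and a hypergeometric motive of rank $\le2$ at $1/(1-x)$. In rank one that motive is trivial over $\Omega$.

The rank two motives at $x$ are exactly the motives $R\Gamma_c$ of $\P^1\setminus\{0,1,x,\infty\}$ with four nonzero Kummer exponents of sum zero. So they are the same as the rank two motives at $1-x$, and at $1/(1-x)$. The same argument applies to $Q(-\nu,-\lambda)$. Now apply $\rho$.
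\end{proof}

\subsection{Determinants}\label{det-sect}

\begin{prop}\label{det}
For every datum of rank $n\ge2$ there is a nonzero morphism
\[
H(a,b)^{\ot n}\longrightarrow x^e(1-x)^{\sum(b_i-a_i)}\ot J
\]
in $\Mot(k(x))$, for some $e$ and $J$.
\end{prop}

\begin{proof}
Read the indices of $a$ and $b$ modulo $n$, and put $N=n(n-1)/2$.

\emph{Step 1: lattices.} Let $L_0=k(x)[z^{\pm1}]$. It is free of rank $n$ over $k(x)[\tau^{\pm1}]$, where $\tau=z^n$. Let $Y$ be the variety of chains of submodules
\[
L_0\supset L_1\supset\cdots\supset L_n,\qquad \dim L_j/L_{j+1}=1,\qquad(\tau-x)L_j\subset L_{j+1}.
\]
It is an iterated $\P^{n-1}$-bundle of dimension $2N$. Put $w_i=z^{i+1}-z^i$. For $L=L_j$ consider the elements
\[
P_i=z^i\wedge\cdots\wedge z^{i+j-1},\qquad W_i=w_i\wedge\cdots\wedge w_{i+j-1}\qquad(i\in\Z)
\]
of the line $\det(L_0/L)$. They satisfy $P_{i+n}=x^jP_i$ and $W_{i+n}=x^jW_i$.

Call $L$ \emph{generic} if all $P_i$ and $W_i$ are nonzero. Let $[u,v]$ denote the span of $z^u,\dots,z^v$, and let $[u,v]'$ be its subspace of elements vanishing at $z=1$. Then $L$ is generic if and only if $L\cap[i,i+j-1]=L\cap[i,i+j]'=0$ for all $i$. On the locus where $L_j$ is generic, put
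\[
\cA_j=\prod_{i=1}^nP_i^{\,a_{i-1}-b_{i+j}}\,W_i^{\,b_{i+j}-a_i}.
\]
This is well defined because the exponents add up to zero. The lattice $L_0$ is generic and $\cA_0$ is trivial.

\emph{Step 2: one modification.} Fix $L=L_j$ and trivialize $\det(L_0/L)$. Put
\[
\ell_i=\sum_{s=0}^j(-1)^s\bigl(z^i\wedge\cdots\widehat{z^{i+s}}\cdots\wedge z^{i+j}\bigr)z^{i+s},
\]
and define $m_i$ by the same formula with $w_i,\dots,w_{i+j}$. By Cramer's rule, $\ell_i\in L\cap[i,i+j]$ and $m_i\in L\cap[i,i+j+1]'$. The extreme coefficients of $\ell_i$ are $P_{i+1}$ and $\pm P_i$, and $\ell_i(1)=W_i$. The coefficient of $z^i$ in $m_i$ is $-W_{i+1}$.

The next lattice $L'=L_{j+1}$ is the kernel of a linear form $\varphi$ on $L/(\tau-x)L$. Its minors are $P'_i=\varphi(\ell_i)$ and $W'_i=\varphi(m_i)$.

Suppose that $L$ is generic. Modulo the $\ell_i$, every Laurent polynomial reduces to an element of $[0,j-1]$. So the $\ell_i$ span $L$, and $\ell_1,\dots,\ell_n$ is a basis of the module $L$. Moreover
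\[
P_{i+1}m_i=W_i\ell_{i+1}-W_{i+1}\ell_i,
\]
because the difference of the two sides lies in $L\cap[i+1,i+j+1]'=0$. Hence the functions
\[
t_i=\frac{W_iP'_{i+1}}{W_{i+1}P'_i}\qquad\text{satisfy}\qquad t_i-1=\frac{P_{i+1}W'_i}{W_{i+1}P'_i},\qquad t_1\cdots t_n=x .
\]
They identify the set of generic $L'\subset L$ with $E$. Substituting these expressions gives
\begin{equation}\label{hecke}
\cA_{j+1}\cong\cA_j\ot\prod_it_i^{a_i}(1-t_i)^{b_{i+j+1}-a_i}\ot x^{e_j}
\end{equation}
for some $e_j$.

\emph{Step 3: vanishing.} In this step we work over $\C$. We claim that if $L$ is not generic, then $\cA_{j+1}$ has no cohomology with compact supports on the set of generic $L'\subset L$. We may assume that this set is not empty. Then $\ell_i$ and $m_i$ are nonzero and span the spaces $L\cap[i,i+j]$ and $L\cap[i,i+j+1]'$.

The length of a Laurent polynomial is its highest exponent minus its lowest. Choose a module basis of $L$ of minimal total length. Its lowest exponents are distinct modulo $n$, and so are its highest exponents. Otherwise we could shorten one element by subtracting a multiple of another.

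The $\tau$-translates of this basis form a $\C$-basis $(f_p)_{p\in\Z}$ of $L$. Here $f_{p+n}=\tau f_p$, the lowest exponent of $f_p$ is $p$, its highest exponent is $q(p)$, and $q$ is a permutation of $\Z$. Each space $L\cap[u,v]$ is spanned by the $f_p$ that it contains.

We may assume that $f_p(1)=0$ for some $p$. To see this, suppose first that $q$ is increasing. Then $q(p)=p+j$, all $P_i$ are nonzero, and $f_i$ is proportional to $\ell_i$. As $L$ is not generic, some $W_i=\ell_i(1)$ vanishes. If $q$ is not increasing, there are $p<p'$ with $q(p')<q(p)$. Either $f_{p'}(1)=0$, or we subtract a suitable multiple of $f_{p'}$ from $f_p$, and likewise for its translates.

Fix such a $p$ and write $q=q(p)$. A generic $L'$ contains an element of $[p,p+j+1]$ with lowest exponent $p$. Its expansion involves $f_p$, so $q\le p+j+1$.

Let $\Gm$ act on the module $L$ by scaling the translates of $f_p$ and fixing the other basis vectors. This action preserves the spaces $L\cap[u,v]$ and evaluation at $z=1$. So it scales each $\ell_i$ and $m_i$, and it acts on the set of generic $L'$. Modulo $n$, the weight is $1$ on $\ell_i$ for $q-j\le i\le p$ and on $m_i$ for $q-j-1\le i\le p$. All other weights are $0$. The indices in each range are distinct modulo $n$, since a line contains at most one translate of $f_p$. The exponent of $\cA_{j+1}$ along the orbits is therefore
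\[
\sum_{i=q-j}^p(a_{i-1}-b_{i+j+1})+\sum_{i=q-j-1}^p(b_{i+j+1}-a_i)=b_q-a_p\ne0 .
\]
A local system which is equivariant for a nontrivial Kummer character of $\Gm$ has no cohomology with compact supports. This proves the claim.

\emph{Step 4: the cycle.} Let $Y^j\subset Y$ be the open set where $L_j,\dots,L_n$ are generic. By Step 2, $Y^0\cong E^n$. By \eqref{hecke} and Lemma \ref{twist}(1), $R\Gamma_c(Y^0,\cA_n)$ is isomorphic in $\Mot(k(x))$ to $H(a,b)^{\ot n}$, up to a Jacobi motive and a power of $x$.

By \eqref{hecke}, Step 3 and the K\"unneth formula, $\cA_n$ has no cohomology with compact supports on $Y^{j+1}\setminus Y^j$. Hence
\begin{equation}\label{ext}
H_c^*(Y^0,\cA_n)\xrightarrow{\ \sim\ }H_c^*(Y^n,\cA_n).
\end{equation}

Let $Z\subset Y$ be defined by $L_n=(\tau-x)L_0$. It is the flag variety of $L_0/(\tau-x)L_0$, of dimension $N$. On $Z$ the minors of $L_n$ are $P_i=\pm x^iP_0$ and $W_i=\pm(1-x)P_i$. So $Z\subset Y^n$, and $\cA_n|_Z$ is the pullback of the motive $A=x^{e'}(1-x)^{\sum(b_i-a_i)}$ over $k(x)$, for some $e'$. Restriction and trace give a morphism of Chow motives
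\[
R\Gamma_c(Y^0,\cA_n)\longrightarrow R\Gamma_c(Z\cap Y^0,\cA_n)\longrightarrow A\ot\L^N .
\]
By \eqref{ext}, its realization is the restriction map $H_c^{2N}(Y^n,\cA_n)\to H^{2N}(Z,\cA_n)$. We must show that this map is nonzero.

Let $\mathfrak n$ be the rank $N$ bundle on $Y$ of endomorphisms of $L_0/L_n$ which send each $L_j/L_n$ into $L_{j+1}/L_n$. The section $\tau-x$ of $\mathfrak n$ has zero set $Z$, and $\mathfrak n|_Z$ is the cotangent bundle of $Z$. Since $Z$ is compact and $\cA_n$ is trivial on a tubular neighbourhood of $Z$, the localized Euler class defines an element of $H_c^{2N}(Y^n,\cA_n)$. Its restriction to $Z$ has degree $\pm\chi(Z)=\pm n!\ne0$.
\end{proof}

\section{Proof of Main Theorem}

We work in $\Mot(\Omega)$. Every object and every morphism descends to a finite extension of $k(y)$. So the subspace $M^\fin$ of the realization of $M$ fixed by the connected monodromy group is well defined, and it is functorial in $M$. Consider the property
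\begin{enumerate}
\item[\bf(P)] $M^\fin$ is spanned by the images of morphisms from Jacobi motives to $M$.
\end{enumerate}
It passes to direct sums, direct summands and twists by Jacobi motives. We shall prove it for $h(X_\Omega)$.

Let $\Xi\subset\Omega$ be the set of nonconstant elements of the form $cy^r$ with $c\in k^\times$ and $r\in\Q$. Call a datum \emph{classical} if $G$ is $\SL_n$ with $n\ge2$, or $\Sp_n$ or $\SO_n$ with $n\ge4$. Let $\Sigma$ be the set of all $H(a,b;\xi)$ with $(a,b)$ classical and $\xi\in\Xi$.

\begin{lem}\label{all}
$H(a,b;\xi)\in\langle\Sigma\rangle$ for every datum $(a,b)$ and every $\xi\in\Xi$.
\end{lem}
\begin{proof}
We use induction on the rank, following the cases of Theorem \ref{BH}. In case (a), Theorem \ref{finite} gives $H(a,b;\xi)\cong J^{\oplus n}$.

In case (b), Lemma \ref{mult} gives $\cH(a,b)\sim[m]_!\cH(a',b')$ for a datum of rank $n/m$. By \eqref{rho}, the class of $H(a,b;\xi)$ equals
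\[
\pm[J]\sum_{\zeta^m=\xi/c}[H(a',b';\zeta)]
\]
plus a combination of Jacobi motives. Apply Lemma \ref{KS}(1).

In case (c), either the datum is classical or Proposition \ref{clausen} lowers the rank.
\end{proof}

\begin{lem}\label{strata}
If $X$ is of hypergeometric type, then $h(X_\Omega)\in\langle\Sigma\rangle$.
\end{lem}
\begin{proof}
By Lemmas \ref{KS}(1) and \ref{all}, it suffices to write the class of a circuit variety $Z$ as a combination of Jacobi motives and Jacobi twists of motives $H(a,b;\xi)$ with $\xi\in\Xi$. By \eqref{orth},
\[
\L^r[Z]=\sum_{z\in T}\sum_{u\in\A^r}\psi\bigl(u_1f_1(z)+\cdots+u_rf_r(z)\bigr).
\]
Split the sum according to which $u_j$ vanish. Each piece is a sum of $\psi(\sum_{i\in I}c_i\chi_i)$ over a torus, for a subset $I$ of the characters.

The map $(\chi_i)_{i\in I}$ from this torus to $\Gm^I$ is either onto, or has image $\{v^\gamma=1\}$ with $\gamma$ as in Definition \ref{type}. We have $\sum\gamma_i=0$, since each $\chi_i$ has degree one in $u$. The direct image of $1$ is a power of $\L-1$ times a finite sum of Kummer classes $v^\alpha$ on the image.

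Now replace $v_i$ by $v_i/c_i$. Each term becomes either a product of Gauss sums or $\Psi_{\gamma,\alpha}(\xi)$, where $\xi=\prod c_i^{\gamma_i}\in\Xi$. The assertion follows from \eqref{circuit} and \eqref{rho}.
\end{proof}

It remains to prove {\bf(P)} for tensor products of finitely many $H_i=H(a^i,b^i;\xi_i)\in\Sigma$ and their duals. We may assume that for $i\ne j$, the motive $H_j$ is not isomorphic to $H_i\ot J$ or to $H_i^\vee\ot J$. Using \eqref{elem} and replacing $y$ by a root, we may also assume that $\xi_i=c_iy^{r_i}$ with integers $r_i>0$. Let $\V_i$ be the local system of $H_i$ on the $y$-line, and let $G_i$ be its connected monodromy group.

\begin{lem}\label{goursat}
The connected monodromy group of $\bigoplus\V_i$ is $\prod G_i$.
\end{lem}
\begin{proof}
Its Lie algebra $\fg$ surjects onto each $\fg_i=\mathrm{Lie}\,G_i$, so it is semisimple. The fundamental group permutes the simple ideals of $\fg$. Those which survive in $\fg_i$ form a single orbit: either $\fg_i$ is simple, or $\fg_i=\mathfrak{so}_4$ and a reflection exchanges its two factors. So if the lemma fails, two of these orbits coincide. Then there is a monodromy-equivariant isomorphism $\fg_i\cong\fg_j$, compatible with the maps from $\fg$, for some $i\ne j$.

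A pseudo-reflection is not a scalar. Hence the local monodromy at a point of $\Gm$ acts nontrivially on $\fg_i$ exactly when $c_iy^{r_i}=1$ at that point. It follows that $\xi_i=\xi_j$. Let $\sigma$ be the local monodromy at such a point.

The only isomorphisms between distinct members of our list are $\mathfrak{sp}_4\cong\mathfrak{so}_5$ and $\mathfrak{sl}_4\cong\mathfrak{so}_6$. In the first case $\sigma$ would act with infinite order on one side and with order $2$ on the other. In the second it would be inner on one side and outer on the other. So $G_i$ and $G_j$ are the same classical group.

As a $\fg_i$-module, $\V_j$ is thus the twist of the standard representation by an automorphism. It is therefore $\V_i$ or $\V_i^\vee$, unless $\fg_i=\mathfrak{so}_8$ and $\V_j$ is a half-spin representation. The latter is impossible, because $\sigma$ exchanges the half-spin representations and preserves the class of $\V_j$.

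Connected monodromy groups do not change under finite covers. So on the $x$-line, $\V(a^j,b^j)$ is a rank one twist of $\V(a^i,b^i)$ or of its dual. By Lemmas \ref{pure} and \ref{twist} and by \eqref{elem}, $H_j$ is isomorphic to $H_i\ot J$ or $H_i^\vee\ot J$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{goursat}, it is enough to prove {\bf(P)} for $H^{\ot p}\ot(H^\vee)^{\ot q}$ with a single $H\in\Sigma$. We use the first fundamental theorem of invariant theory \cite{Weyl}. It says that the $G$-invariants are spanned by permutations of tensor products of three kinds of basic tensors. We check that each of them spans the image of a morphism from a Jacobi motive.

(i) \emph{The identity in $H\ot H^\vee$.} It is the image of the coevaluation map.

(ii) \emph{The invariant form, when $G=\Sp_n$ or $\SO_n$.} Here $\V(a,b)$ is a rank one twist of its dual. So $H^\vee\cong H\ot J$, by Lemmas \ref{pure} and \ref{twist}. We may therefore take $q=0$. The coevaluation map gives a nonzero morphism $J^{-1}\to H\ot H$, whose image is the unique invariant line.

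(iii) \emph{The determinants in $H^{\ot n}$ and $(H^\vee)^{\ot n}$, when $G=\SL_n$ or $\SO_n$.} The morphism of Proposition \ref{det} realizes to a nonzero $G$-invariant linear form on $\V(a,b)^{\ot n}$. For $\SL_n$ this is necessarily a multiple of the determinant. For $\SO_n$, the reflection at $x=1$ acts on it by $e^{2\pi i\sum(b_j-a_j)}=-1$. All invariants of degree $n$ built from the quadratic form are fixed by reflections, so it is again a multiple of the determinant. Dualizing gives the determinant in $(H^\vee)^{\ot n}$. The datum $(-a,-b)$ gives the one in $H^{\ot n}$.

Thus every object of $\langle\Sigma\rangle$ satisfies {\bf(P)}. By Lemma \ref{strata}, so does $h(X_\Omega)$.

A Jacobi motive is a summand of a Tate twist of the motive of a product of Fermat curves. A correspondence with coefficients in $\ol\Q$ is a linear combination of rational ones. The image of a correspondence over $\Omega$ from a variety defined over $k$ consists of classes with finite orbit. This proves the theorem for transcendental $y$.

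The subspaces $H^*(X_y,\Q)^\fin$ form a local system on $U(\C)$. Specializing the correspondences therefore proves the theorem for every $y\in U(\C)$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{hodge}, \ref{tate} and \ref{log}]
The power $X^r$ is of hypergeometric type. The cohomology of a Fermat curve of positive genus is a quotient of that of its Jacobian, which is of CM type. So Theorem \ref{main} gives a surjection
\begin{equation}\label{surj}
\bigoplus_iH^*(B_i)(n_i)\longrightarrow H^*(X_y^r)^\fin,
\end{equation}
induced by algebraic correspondences from CM abelian varieties $B_i$.

For $y$ outside a countable set, every Hodge class on every $X_y^r\times A$ has finite monodromy orbit \cite[Proposition 7.5]{DeligneK3}. Here we use that there are only countably many CM abelian varieties $A$. Such a class lies in $H^*(X_y^r)^\fin\ot H^*(A)$. Polarizable Hodge structures are semisimple, so it lifts through \eqref{surj} to Hodge classes on the $B_i\times A$. These are algebraic by \cite{OAI}. This proves Corollary \ref{hodge}.

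For Corollary \ref{tate}, descend the family to a number field. Consider the action of the arithmetic fundamental group of $U$ on $H^*(X_y,\Q_\ell)\oplus\Q_\ell(1)$. The Lie algebra of the geometric image is semisimple. Under this hypothesis, Cadoret and Tamagawa \cite{CT} prove that for all but finitely many points $y$ of bounded degree, the image of the Galois group of $y$ is open in the whole image. For such $y$, a Tate class on $X_y^r$ has finite geometric monodromy orbit.

The correspondences in \eqref{surj} can be taken over a number field, and the Galois action on the left side is semisimple. So the class lifts to Tate classes on the $B_i$. These are $\Q_\ell$-linear combinations of Hodge classes \cite{Pohlmann}, and hence of algebraic classes.

For Corollary \ref{log}, write $h=[Z]$, where $Z$ is a rational cycle which we may take over $\Omega$. The direct image of $\eta\cdot Z$ lies in $\mathrm{CH}^1(\Omega,1)\ot\Q=\Omega^\times\ot\Q$, and on this group the regulator is the logarithm. Since the regulator is compatible with products and direct images, this logarithm is $\langle\mathrm{reg}\,\eta,h\rangle$.
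\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} D. Arapura and S.-J. Kang, \emph{Coniveau and the Grothendieck group of varieties}, Michigan Math. J. 54 (2006).
\bibitem{AO} M. Asakura and N. Otsubo, \emph{A functional logarithmic formula for hypergeometric functions ${}_3F_2$}, arXiv preprint, 2018.
\bibitem{AOT} M. Asakura, N. Otsubo and T. Terasoma, \emph{An algebro-geometric study of special values of hypergeometric functions ${}_3F_2$}, Nagoya Math. J. 236 (2019).
\bibitem{Ayoub} J. Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}, J. Inst. Math. Jussieu 9 (2010).
\bibitem{BCM} F. Beukers, H. Cohen and A. Mellit, \emph{Finite hypergeometric functions}, Pure Appl. Math. Q. 11 (2015).
\bibitem{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).
\bibitem{Bondarko} M. Bondarko, \emph{Weights for relative motives: relation with mixed complexes of sheaves}, Int. Math. Res. Not. (2014).
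\bibitem{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. 162 (2013).
\bibitem{CD} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.
\bibitem{CL} R. Cluckers and F. Loeser, \emph{Constructible exponential functions, motivic Fourier transform and transfer principle}, Ann. of Math. 171 (2010).
\bibitem{HodgeII} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem{DeligneK3} P. Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. 15 (1972).
\bibitem{DeligneEps} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349 (1973); and letter to J.-P. Serre (1974), appendix to S. Bloch and H. Esnault, Math. Ann. 321 (2001).
\bibitem{EG} R. Evans and J. Greene, \emph{Clausen's theorem and hypergeometric functions over finite fields}, Finite Fields Appl. 15 (2009).
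\bibitem{HNY} J. Heinloth, B. C. Ng\^o and Z. Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. 177 (2013).
\bibitem{KY} M. Kamgarpour and L. Yi, \emph{Geometric Langlands for hypergeometric sheaves}, arXiv:2006.10870.
\bibitem{Katz} N. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, 1990.
\bibitem{LS} F. Loeser and C. Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. 66 (1991).
\bibitem{Milne} J. S. Milne, \emph{On the Hodge, Tate, and standard conjectures for abelian varieties}, arXiv:2612.32557.
\bibitem{OAI} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint, 2026, github.com/openai/math.
\bibitem{OY} N. Otsubo and T. Yamazaki, \emph{Motivic Gauss and Jacobi sums}, arXiv:2402.06072.
\bibitem{Pohlmann} H. Pohlmann, \emph{Algebraic cycles on abelian varieties of complex multiplication type}, Ann. of Math. 88 (1968).
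\bibitem{Schoen} C. Schoen, \emph{Hodge classes on self-products of a variety with an automorphism}, Compositio Math. 65 (1988).
\bibitem{Serre} J.-P. Serre, \emph{Groupes alg\'ebriques et corps de classes}, Hermann, 1959.
\bibitem{Shioda} T. Shioda, \emph{The Hodge conjecture for Fermat varieties}, Math. Ann. 245 (1979).
\bibitem{Terasoma} T. Terasoma, \emph{Multiplication formula for hypergeometric functions}, in: Algebraic cycles and related topics, World Scientific, 1995.
\bibitem{Weyl} H. Weyl, \emph{The classical groups}, Princeton University Press, 1939.
\end{thebibliography}
\end{document}
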